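# The complement of a smooth cubic surface: a proof of Gizatullin's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every isomorphism between complements of smooth cubic surfaces in $\mathbb P^3$ is induced by a projective transformation. This proves a conjecture of Gizatullin. More generally, every isomorphism between affine cubic threefolds with smooth surface at infinity is affine-linear, and the analogous statement holds for del Pezzo threefolds of degrees 1 and 2. It follows that for $n\le 4$ a smooth hypersurface of $\mathbb P^n$ is determined by its complement up to projective equivalence.

## 1. Introduction

We work over $\mathbb C$.

### 1.1. The problem and previous results

Let $H,H'\subset\mathbb P^n$ be irreducible hypersurfaces. Does an isomorphism $\mathbb P^n\setminus H\to\mathbb P^n\setminus H'$ extend to $\mathbb P^n$? Are $H$ and $H'$ at least projectively equivalent?

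Yoshihara [Yo] conjectured a positive answer to the second question for $n=2$. Blanc [Bl] disproved this, and Costa [Co] and Hemmig [He] found further counterexamples. Blanc, Poloni and Van Santen [BPV] gave counterexamples for all $n\ge3$ and all degrees $\ge 3$, except for cubic surfaces. All these hypersurfaces are singular.

If an isomorphism does not extend, then $H$ and $H'$ are birationally ruled [Pu, Proposition 1]. The first smooth hypersurfaces of degree $\geq 3$ about which this says nothing are cubic surfaces. In 2005 Gizatullin conjectured that *the complement of a smooth cubic surface has only linear automorphisms*; see [Pu, §2].

There are two companion conjectures. They assert that $\operatorname{Aut}(X\setminus S)=\operatorname{Aut}(X,S)$ for a smooth hyperplane section $S$ of a smooth cubic threefold $X$ [CDP, Conjecture 1.1], or of a smooth quartic double solid $X$ (Dubouloz; see [Pu, §2]). In [BPV] the extension problem is described as wide open for every smooth cubic surface.

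The best previous results are the following.

* Cheltsov, Park and Won [CPW] proved that the affine cone over a smooth cubic surface has no nontrivial $\mathbb G_a$-action.
* The automorphism group of the complement of a smooth del Pezzo surface of degree 2 or 3 in its weighted projective space contains no nontrivial connected algebraic group. In degree 1 all automorphisms extend, by work of Grinenko. See [CDP, §4] and [DK].
* Cheltsov, Dubouloz and Park [CDP, §2] proved Gizatullin's conjecture for automorphisms defined over a field over which the cubic surface has no rational point. Their general criterion over $\mathbb C$ requires Tian's invariant $\alpha(S)$ to be at least 1. Every smooth cubic surface has $\alpha(S)\le 3/4$.
* Pukhlikov [Pu] settled the extension problem for a class of singular rational hypersurfaces of degree at least $n+1$.

### 1.2. Results

For $d\in\{1,2,3\}$, grade $\mathbb C[x,y,z,t]$ and define an integer $e$ as follows.

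| $d$ | $\deg(x,y,z,t)$ | $e$ |
|---|---|---|
| 3 | $(1,1,1,1)$ | 3 |
| 2 | $(2,1,1,1)$ | 4 |
| 1 | $(3,2,1,1)$ | 6 |

Let $\mathbb P$ be the corresponding weighted projective space. Let $F$ be homogeneous of degree $e$, with an isolated critical point at the origin. Then $S=\{F=0\}\subset\mathbb P$ is a smooth del Pezzo surface of degree $d$, with anticanonical ring $\mathbb C[x,y,z,t]/(F)$. Every smooth del Pezzo surface of degree $d$ arises in this way.

**Theorem A.** *Let $S,S'\subset\mathbb P^3$ be smooth cubic surfaces. Every isomorphism $\mathbb P^3\setminus S\to\mathbb P^3\setminus S'$ is the restriction of a projective transformation. In particular, $\operatorname{Aut}(\mathbb P^3\setminus S)$ is the finite group $\operatorname{Aut}(S)$.*

*Likewise, for smooth del Pezzo surfaces $S,S'\subset \mathbb P$ of degree 1 or 2, every isomorphism $\mathbb P\setminus S\to\mathbb P\setminus S'$ extends to an automorphism of $\mathbb P$.*

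An *affine del Pezzo threefold of degree $d$* is a hypersurface
$$U=\{G=0\}\subset\mathbb A^4,\qquad G=F+(\text{arbitrary terms of degree}<e),$$
with $F$ as above. Homogenizing $G$ with a new variable of degree 1 gives a projective threefold $X$ with $X\setminus U=S$. We allow $U$ to be singular. The *degree* of $f\in\mathcal O(U)$ is the least degree of a polynomial representing $f$.

**Theorem B.** *Every isomorphism $U\to U'$ between affine del Pezzo threefolds of degree at most 3 preserves the degrees of regular functions. It therefore extends to an isomorphism $(X,S)\to(X',S')$. In degree 3 it is the restriction of an affine-linear automorphism of $\mathbb A^4$.*

Theorem B proves both companion conjectures. It shows, for example, that the automorphism group of the affine variety $x^3+y^3+z^3+t^3=1$ is $\mu_3^4\rtimes\mathfrak S_4$.

**Corollary C.** *Let $2\le n\le4$. Let $H\subset\mathbb P^n$ be a smooth hypersurface of degree at least 3, and let $H'\subset \mathbb P^n$ be any reduced hypersurface. Every isomorphism $\mathbb P^n\setminus H\to\mathbb P^n\setminus H'$ is the restriction of a projective transformation.*

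Quadrics are determined by their complements [BPV, Theorem B], and so are hyperplanes. Hence the analogue of Yoshihara's conjecture holds for all smooth hypersurfaces of $\mathbb P^n$ with $n\le4$.

Both hypotheses on $S$ are needed. The complement of any singular irreducible cubic surface has non-extendable automorphisms [CDP, BPV]. The affine cones over del Pezzo surfaces of degree at least 4 carry nontrivial $\mathbb G_a$-actions [KPZ], and hence automorphisms of unbounded degree.

### 1.3. The method

The threefold $U$ has a volume form $\Omega$, unique up to a scalar. We recognize the functions $f$ of degree 1 from the poles of the fractional forms $\Omega/f^b$.

Suppose first that the leading term of $f$ defines a log canonical anticanonical $\mathbb Q$-divisor on $S$. Then inversion of adjunction gives the estimate we need, as in [CDP].

Otherwise, [CPW] provides a distinguished hyperplane section $\{t=0\}$. We attach to it a second filtration of $\mathcal O(U)$, whose weights are those of a Du Val singularity of type $D$ or $E$. The two filtrations give $f$ a Newton polygon in the plane. In the main case we degenerate $U$ along the edge where this polygon crosses the diagonal. This reduces the estimate to a statement about invariants of binary polyhedral groups, which we prove in §3.

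## 2. Preliminaries

### 2.1. Logarithmic forms

We use the terminology of [KM], and abbreviate log canonical to *lc*. Let $K$ be a function field and $\eta$ a nonzero rational differential form of top degree. A *divisorial valuation* is $v=c\operatorname{ord}_E$, where $c\in\mathbb Q_{>0}$ and $E$ is a prime divisor on a normal model of $K$. Put
$$A_\eta(v)=c\,(1+\operatorname{ord}_E\eta).$$
For $h\in K^*$ and $b\in\mathbb Q$, we call the symbol $\eta/h^b$ **logarithmic** if
$$A_\eta(v)\ge b\,v(h)\quad\text{for every divisorial valuation }v\text{ of }K.$$

We use three standard facts.

**(L1)** Let $Y$ be a normal model of $K$, and put $B=b\operatorname{div}h-\operatorname{div}\eta$, which need not be effective. If $v$ has a centre on $Y$, its log discrepancy with respect to $(Y,B)$ is $A_\eta(v)-b\,v(h)$. So $(Y,B)$ is lc if $\eta/h^b$ is logarithmic, and the converse holds if $Y$ is proper.

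**(L2)** Being logarithmic can be tested after a finite extension of $K$ [KM, Proposition 5.20].

**(L3)** If $\eta/h^b$ is logarithmic, so is $(\eta\wedge\frac{ds}s)/h^b$ on $K(s)$. Moreover, for $v$ divisorial and $\lambda\in\mathbb Q_{>0}$, the formula
$$\tilde v\Big(\sum a_js^j\Big)=\min_j\,\big(v(a_j)+j\lambda\big)$$
defines a divisorial valuation of $K(s)$ with $A_{\eta\wedge ds/s}(\tilde v)=A_\eta(v)$. Both assertions are checked on the product of a log resolution with $\mathbb P^1$, where $\tilde v$ is a monomial valuation.

### 2.2. Results quoted

**Inversion of adjunction** [Ka]. Let $V_0$ be a normal Cartier divisor in a normal Gorenstein variety $\mathcal V$. Let $B$ be an effective $\mathbb Q$-Cartier divisor whose support does not contain $V_0$. If $(V_0,B|_{V_0})$ is lc at a point, then $(\mathcal V,V_0+B)$ is lc at that point.

**Connectedness** (Kollár–Shokurov; [KM, Theorem 5.48]). Let $Y$ be a normal projective variety and $B$ an effective $\mathbb Q$-divisor with $-(K_Y+B)$ ample. Then the non-klt locus of $(Y,B)$ is connected.

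**The Cheltsov–Park–Won theorem** [CPW, Theorem 1.12]. Let $S$ be a smooth del Pezzo surface of degree at most 3, and let $D\sim_{\mathbb Q}-K_S$ be effective. Suppose that $(S,D)$ is not lc at a point $P$. Then there is a unique $T\in|-K_S|$ such that $(S,T)$ is not lc at $P$, and $\operatorname{Supp}D$ contains every component of $T$.

### 2.3. Passing to leading terms

For an irreducible polynomial $H\in\mathbb C[x_1,\dots,x_k]$, let $\Omega_H$ be the Poincaré residue of $dx_1\wedge\dots\wedge dx_k/H$. It has no zeros or poles on the smooth locus of $\{H=0\}$.

Fix positive integer weights $w_i=w(x_i)$. Write $w(f)$ for the weighted degree of a polynomial $f$, and call its homogeneous component of that degree its *top part*. Put
$$\iota=\sum w_i-w(H).$$

**Lemma 2.1.** *Suppose that the top part $H_0$ of $H$ is irreducible and that $V_0=\{H_0=0\}$ is normal. Let $f$ be a polynomial whose top part $f_0$ is not divisible by $H_0$, and let $b\in\mathbb Q_{>0}$.*

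1. *Let $v$ be a divisorial valuation of the function field of $V=\{H=0\}$. Choose $\lambda\in\mathbb Q_{>0}$ with $v(x_i)\ge-\lambda w_i$ for all $i$, and let $I$ be the set of indices where equality holds. If $(V_0,b\operatorname{div}f_0)$ is lc on the open set $\{x_i\ne0\text{ for all }i\in I\}$, then*
$$A_{\Omega_H}(v)-b\,v(f)\ \ge\ \lambda\,\big(b\,w(f)-\iota\big).$$
2. *If $b\,w(f)=\iota$ and $\Omega_{H_0}/f_0^b$ is logarithmic, then $\Omega_H/f^b$ is logarithmic.*

*Proof.* Put $X_i=s^{w_i}x_i$. Then $\tilde H=s^{w(H)}H$ and $\tilde f=s^{w(f)}f$ are polynomials in $X_1,\dots,X_k,s$. Let $\mathcal V=\{\tilde H=0\}$. Its Cartier divisor $\{s=0\}$ is $V_0$, and $\mathcal V\setminus V_0\cong V\times\mathbb C^*$. Since $V_0$ is normal, $\mathcal V$ is normal near $V_0$. We have
$$\tilde f|_{V_0}=f_0,\qquad \Omega_{\tilde H}/s=\pm\, s^{\iota}\,\Omega_H\wedge\frac{ds}s .$$

Extend $v$ to $\tilde v$ as in (L3). Then $\tilde v(s)=\lambda>0$ and $\tilde v(X_i)\ge0$, with equality for $i\in I$. So $\tilde v$ has a centre on $\mathcal V$, whose generic point lies in the given open subset of $V_0$. By inversion of adjunction, $(\mathcal V,V_0+b\operatorname{div}\tilde f)$ is lc at this point. By (L1) and (L3),
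$$0\le \iota\lambda+A_{\Omega_H}(v)-b\,\big(v(f)+\lambda w(f)\big).$$
This proves (1). For (2), apply (1) to each $v$, with $\lambda$ sufficiently large. ∎

**Lemma 2.2.** *Let $H,g\in\mathbb C[x,y,z,t]$ be $w$-homogeneous, with $H\nmid g$ and $b\,w(g)=\iota$. Suppose that $H$ and $H_1=H(x,y,z,1)$ are irreducible, and put $h=g(x,y,z,1)$. If $\Omega_{H_1}/h^b$ is logarithmic, then so is $\Omega_H/g^b$.*

*Proof.* The weighted $\mathbb C^*$-action gives a dominant, generically finite map $\{H_1=0\}\times\mathbb C^*\to\{H=0\}$. It pulls $g$ back to $s^{w(g)}h$, and $\Omega_H$ back to a constant multiple of $s^\iota\,\Omega_{H_1}\wedge\frac{ds}s$. The powers of $s$ cancel in $\Omega_H/g^b$. Now apply (L3) and (L2). ∎

## 3. Invariants of binary polyhedral groups

The next proposition is the central estimate. Its proof combines connectedness with a finite symmetry group, an idea that goes back to Nadel [Na].

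**Proposition 3.1.** *Let $\Gamma\subset\mathrm{SL}_2(\mathbb C)$ be a finite non-cyclic group, and let $\beta\ge1$ be an integer. Let*
$$h=\sum_{\substack{n_-\le n\le n_+\\ n\equiv n_+\ (\mathrm{mod}\ \beta)}}h_n\ \in\ \mathbb C[\sigma,\tau]^\Gamma,$$
*where $h_n$ is homogeneous of degree $2n$ and $h_{n_-},h_{n_+}\neq0$. Let $\rho>0$ be rational with $n_-\le\rho\le n_+$, and put $\nu=n_+/\rho$. Assume one of the following:*

* *(a) $\nu\le\beta$;*
* *(b) $\nu\le\beta+1$, and $\Gamma$ has no nonzero invariant form of degree $2\beta$.*

*Then $(d\sigma\wedge d\tau)/h^{1/\rho}$ is logarithmic.*

*Proof.* Since $\Gamma$ is not cyclic, it fixes no point of $\mathbb P^1$.

*Step 1: the origin.* The roots of $h_{n_-}$ in $\mathbb P^1$ lie in $\Gamma$-orbits of size at least 2. So each has multiplicity at most $n_-$.

Blow up the origin of $\mathbb C^2$. In the log pull-back of $\frac1\rho\operatorname{div}h$, the exceptional curve has coefficient $2n_-/\rho-1\le1$. The rest of the log pull-back has local intersection number at most $n_-/\rho\le1$ with this curve at every point. By inversion of adjunction, $(\mathbb C^2,\frac1\rho\operatorname{div}h)$ is lc at the origin.

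*Step 2: a compactification with effective boundary.* Let $Y=\mathbb P(1,1,2\beta)$, with coordinates $(\sigma:\tau:u)$ and vertex $o=(0:0:1)$. Let $E=\{u=0\}$, and let $C$ be the divisor of degree $2n_+$ defined by $\sum h_nu^{(n_+-n)/\beta}$. It does not contain $E$. Put
$$B=\frac1\rho\,C+\varepsilon E,\qquad \varepsilon=1-\frac{\nu-1}\beta .$$
Since $1\le\nu\le\beta+1$, we have $0\le\varepsilon\le1$. The degree of $B$ is $2\nu+2\beta\varepsilon=2\beta+2$. Thus $B$ is effective and $B\sim_{\mathbb Q}-K_Y$. The group $\Gamma$ acts on $Y$ through $(\sigma,\tau)$ and preserves $B$.

Consider the finite map
$$\pi\colon\mathbb P^2\to Y,\qquad(\sigma:\tau:r)\mapsto(\sigma:\tau:r^{2\beta}).$$
Its ramification divisor is $(2\beta-1)L$, where $L=\{r=0\}$. Hence
$$\pi^*(K_Y+B)=K_{\mathbb P^2}+B',\qquad B'=\frac1\rho\,\pi^*C+(3-2\nu)L .$$
Identifying $\mathbb C^2$ with $\{r=1\}$, we have $B'=\frac1\rho\operatorname{div}h-\operatorname{div}(d\sigma\wedge d\tau)$. By (L1) and [KM, Proposition 5.20], it suffices to prove that $(Y,B)$ is lc. By Step 1 it is lc at $o$.

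*Step 3: connectedness.* Suppose that the log canonical threshold $c$ of $B$ is less than 1. Let $\Sigma$ be the non-klt locus of $(Y,cB)$. It is nonempty and $\Gamma$-invariant. It is connected, because $-(K_Y+cB)$ is ample. It does not contain $o$, because $Y$ is klt and $(Y,B)$ is lc at $o$.

The projection $Y\setminus\{o\}\to\mathbb P^1$ is equivariant, so $\Sigma$ is not a single point. Thus $\Sigma$ contains a curve.

Every irreducible curve in $\Sigma$ has coefficient $1/c>1$ in $B$. Its degree is a multiple of $2\beta$, because it avoids $o$. Since $\deg B\le4\beta$, there is exactly one such curve $\Lambda$, and it has degree $2\beta$. Hence $\Lambda=\{u=q(\sigma,\tau)\}$ for a form $q$ of degree $2\beta$.

By uniqueness of $\Lambda$, the form $q$ is $\Gamma$-invariant. It is nonzero, because $\varepsilon\le1$. So (b) fails. Moreover $\Lambda$ occurs with coefficient greater than 1 in $\frac1\rho C$, which has degree $2\nu$. So $\nu>\beta$, and (a) fails. This is a contradiction. ∎

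Taking $\beta=1$ and $n_-=n_+=\rho$ gives the following.

**Corollary 3.2.** *If $h\ne0$ is a $\Gamma$-invariant form of degree $2n>0$, then $(d\sigma\wedge d\tau)/h^{1/n}$ is logarithmic.*

## 4. The second filtration

Let $U=\{G=0\}$ be an affine del Pezzo threefold, and put $\Omega=\Omega_G$.

The surface $S$ is a smooth Cartier divisor on $X$, so $X$ is smooth along $S$. The singular locus of $U$ is therefore both affine and projective, hence finite, and $U$ is normal.

For $0\ne f\in\mathcal O(U)$ we have $\deg f=-\operatorname{ord}_Sf$. The associated graded ring of $\mathcal O(U)$ is the domain $\mathbb C[x,y,z,t]/(F)$. So all units of $\mathcal O(U)$ are constant. It follows that $\Omega$ is, up to a scalar, the only nowhere vanishing 3-form on the smooth locus of $U$.

The degrees of $x,y,z,t$ add up to $e+1$, so $\Omega$ has a double pole along $S$. Thus
$$A_\Omega(\operatorname{ord}_S)=-1. \tag{1}$$

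**Lemma 4.1.** *Let $T\in|-K_S|$, and suppose that $(S,T)$ is not lc at a point $P$. After a degree-preserving change of coordinates on $\mathbb A^4$, we have $T=\{t=0\}$ and*
$$G=F_0+(\text{monomials of weight}<N),$$
*where $\operatorname{wt}t=0$ and the other data are given by a row of the following table.*

| $d$ | $F_0$ | $\operatorname{wt}(x,y,z)$ | $N$ | type | $\kappa$ |
|---|---|---|---|---|---|
| 3 | $x^2t+xy^2+z^3$ | $(6,3,4)$ | 12 | $E_6$ | 6 |
| 3 | $x^2t+xy^2+yz^2$ | $(4,2,3)$ | 8 | $D_5$ | 4 |
| 3 | $x^2t+y^3+z^3$ | $(3,2,2)$ | 6 | $D_4$ | 3 |
| 2 | $x^2+y^3t+yz^3$ | $(9,6,4)$ | 18 | $E_7$ | 6 |
| 2 | $x^2+y^3t+z^4$ | $(6,4,3)$ | 12 | $E_6$ | 4 |
| 1 | $x^2+y^3+z^5t$ | $(15,10,6)$ | 30 | $E_8$ | 6 |

The last two columns are explained after the proof.

*Proof.* Choose coordinates with $T=\{t=0\}$. The point $P$ is a singular point of $T$ and is not a node. In each case below, the coefficients of $F_0$ can be made equal to 1 by rescaling the variables.

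*Degree 3.* Put $P=(1:0:0:0)$. The plane $t=0$ is tangent to $S$ at $P$, so
$$F=x^2t+x\,q(y,z)+c(y,z)+t\,r(x,y,z,t),$$
where $r$ is a quadratic form without an $x^2$ term. The curve $T$ is reduced: a zero of $\partial F/\partial t$ on a multiple component would be a singular point of $S$. Since $P$ is not a node, we may assume that $q=y^2$ or $q=0$.

If $q=y^2$, then $y^2\nmid c$. So either $z^3$ occurs in $c$, or it does not and $yz^2$ does. These are the first two rows. If $q=0$, then $c$ has three distinct roots, and we may take $c=y^3+z^3$.

Translate $t$ so that the monomial $x^2$ does not occur in $G$. In each row, all monomials of $G-F_0$ then have weight less than $N$.

*Degree 2.* Complete the square to get $G=x^2+G_4(y,z,t)$. The top part $F_4$ of $G_4$ defines a smooth plane quartic. The line $t=0$ has contact of order 3 or 4 with it at the image of $P$, which we place at $(1:0:0)$.

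After a linear change of $y$, the form $F_4(y,z,0)$ is a multiple of $yz^3$ or of $z^4$. Smoothness forces $y^3t$ to occur in $F_4$. Translate $t$ to remove $y^3$ from $G$. The remaining monomials outside $F_0$ are of the form $y^iz^jt^k$ with $i+j\le3$ and $i\le2$. They have weight less than $N$.

*Degree 1.* Complete the square and the cube to get
$$G=x^2+y^3+a(z,t)\,y+b(z,t),\qquad \deg a\le4,\quad\deg b\le6.$$
The curve $T$ is cuspidal, so $z^4$ does not occur in $a$ and $z^6$ does not occur in $b$. Smoothness forces $z^5t$ to occur in $b$. Translate $t$ to remove $z^5$. The remaining monomials outside $F_0$ have weight at most $\operatorname{wt}(yz^3)=28$. ∎

The *bidegree* of a monomial is the pair $(n,m)=(\operatorname{wt},\deg)$. Put
$$V_0=\{F_0=0\}\subset\mathbb A^4,\qquad Z=\{F_0(x,y,z,1)=0\}\subset\mathbb A^3,$$
and let $\omega_Z$ be the residue form of $Z$. We use only the following four properties of the table.

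**(P1)** The weights of $x,y,z$ add up to $N+1$. Hence, for positive integers $\alpha,\beta$ and $w=\alpha\operatorname{wt}+\beta\deg$, the $w$-top part of $G$ is $F_0$, and $\iota=\alpha+\beta$.

**(P2)** The surface $Z$ is the quasi-homogeneous Du Val singularity of the indicated type. (In the first two rows, replace $x$ by $x-y^2/2$ to obtain the usual equation.) By Klein's description of these singularities,
$$\mathcal O(Z)\cong\mathbb C[\sigma,\tau]^\Gamma$$
for a finite non-cyclic $\Gamma\subset\mathrm{SL}_2(\mathbb C)$, with weight $n$ corresponding to degree $2n$. The quotient map is étale outside the origin, so $\omega_Z$ pulls back to a constant multiple of $d\sigma\wedge d\tau$. By (L2), the results of §3 therefore apply to $(Z,\omega_Z)$.

**(P3)** The grading by degree identifies $V_0\cap\{t\ne0\}$ with $Z\times\mathbb C^*$, and $F_0(x,y,z,0)$ is squarefree. So the hypersurface $V_0$ is smooth in codimension 1, hence normal. Being a cone, it is irreducible. The polynomial $F(x,y,z,0)$ is also squarefree, because its part of top weight is.

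**(P4)** The number $\kappa$ is the largest ratio $\operatorname{wt}/\deg$ among the variables, so every bidegree satisfies $n\le\kappa m$. If $N_0$ is the least of the weights of $x,y,z$, then $N_0\ge2$ and $N_0^2\ge\kappa$.

## 5. Recognizing the functions of degree one

**Theorem 5.1.** *Let $v$ be a divisorial valuation of $\mathbb C(U)$ such that $A_\Omega(v)=-1$ and $v$ is negative on every nonconstant regular function. If $f\in\mathcal O(U)$ satisfies $v(f)\ge-1$, then $f$ is a polynomial in a single function of degree 1.*

*Proof.* Suppose that $f$ is not a polynomial in a function of degree 1. We show that $v(f)<-1$.

Put $m_1=\deg f$, so that $m_1\ge2$. Let $\bar f$ be the leading form of $f$ in $\mathbb C[x,y,z,t]/(F)$. For a nonzero homogeneous element $p$ of this ring of degree $k>0$, let $D_p\in|-kK_S|$ be its divisor.

Let $\omega_S$ be the residue form of the affine surface $\{F(x,y,z,1)=0\}=S\setminus\{t=0\}$. Its divisor on $S$ is $-D_t$. By (L1), the log discrepancy of a divisorial valuation $\xi$ of $\mathbb C(S)$ with respect to $(S,\frac1kD_p)$ is
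$$A_{\omega_S}(\xi)-\tfrac1k\,\xi(p/t^k). \tag{2}$$

**Step 1: the log canonical case.** Suppose that $(S,\frac1{m_1}D_{\bar f})$ is lc. By (2) and Lemma 2.2, the form $\Omega_F/\bar f^{1/m_1}$ is logarithmic. By Lemma 2.1(2) with $w=\deg$, so is $\Omega/f^{1/m_1}$. Hence $-1\ge v(f)/m_1$, which gives $v(f)\le-2$.

From now on, assume that $(S,\frac1{m_1}D_{\bar f})$ is not lc at some point $P$. Let $T$ be given by the Cheltsov–Park–Won theorem, and take the coordinates of Lemma 4.1.

**Step 2: the Newton polygon.** Order the monomials by degree, then by weight, then lexicographically. The polynomials $G$, $F$ and $F_0$ have the same leading monomial $M$. By division by $G$, represent $f$ by a polynomial none of whose monomials is divisible by $M$. We denote this polynomial by $f$ as well.

No nonempty sum of terms of $f$ is divisible by $F$ or by $F_0$. This has two consequences.

* The polynomial $f$ has degree $m_1$, and its part of degree $m_1$ represents $\bar f$.
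* Each nonzero bihomogeneous component of $f$ is nonzero on $V_0$. By (P3), it remains nonzero on $Z$ after setting $t=1$.

Let $\Pi\subset\mathbb R^2$ be the convex hull of the bidegrees of the monomials of $f$. We single out two vertices, which may coincide:

* $(n_1,m_1)$ maximizes $m$ first and then $n$;
* $(n_2,m_2)$ maximizes $n$ first and then $m$.

Since $f\notin\mathbb C[t]$, we have $n_2\ge N_0\ge2$ and $m_2\ge1$.

**Step 3: we have $n_1<m_1$.** Suppose that $n_1\ge m_1$. Put $\phi=\bar f/t^{m_1}=\bar f(x,y,z,1)\in\mathbb C(S)$.

Apply Lemma 2.1(2) to the hypersurface $F(x,y,z,1)=0$, with the weights $\operatorname{wt}$. Its degeneration is $Z$, and $\iota=1$. The top part of $\phi$ has weight $n_1$ and is nonzero on $Z$. So Corollary 3.2 gives the hypothesis of the lemma, and we obtain
$$A_{\omega_S}(\xi)\ge\tfrac1{n_1}\,\xi(\phi)\quad\text{for all divisorial }\xi. \tag{3}$$
In particular $\phi$ is not constant, since $(S,T)$ is not lc.

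In the ring $\mathbb C[x,y,z,t]/(F)$, write $\bar f=t^{m_1-k}p$ with $p$ not divisible by $t$. Then $\phi=p/t^k$ and $0<k\le m_1$. By (P3) the ideal $(F,t)$ is radical, so $D_p$ does not contain every component of $T$. By the Cheltsov–Park–Won theorem, including the uniqueness of $T$, the pair $(S,\frac1kD_p)$ is lc at $P$. By (2),
$$A_{\omega_S}(\xi)\ge\tfrac1k\,\xi(\phi)\quad\text{whenever the centre of }\xi\text{ contains }P. \tag{4}$$

Now $\frac1{n_1}\le\frac1{m_1}\le\frac1k$. So (3) and (4) give $A_{\omega_S}(\xi)\ge\frac1{m_1}\xi(\phi)$ for all such $\xi$. By (2), the pair $(S,\frac1{m_1}D_{\bar f})$ is lc at $P$. This contradiction proves that $n_1<m_1$.

**Step 4: the case $n_2\le m_2$.** Put $\lambda=-v(t)>0$ and $w=\alpha\operatorname{wt}+\deg$. Choose the integer $\alpha$ so large that:

* the $w$-top part $g$ of $f$ is its component of bidegree $(n_2,m_2)$;
* $v(x)\ge-\lambda w(x)$, $v(y)\ge-\lambda w(y)$ and $v(z)\ge-\lambda w(z)$.

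We also have $v(t)=-\lambda w(t)$. By Corollary 3.2, the pair $(Z,\frac1{n_2}\operatorname{div}g(x,y,z,1))$ is lc. By (P3), the pair $(V_0,\frac1{n_2}\operatorname{div}g)$ is lc on $\{t\ne0\}$. Lemma 2.1(1) and (P1) now give
$$-1-\frac{v(f)}{n_2}\ \ge\ \lambda\Big(\frac{\alpha n_2+m_2}{n_2}-\alpha-1\Big)=\lambda\Big(\frac{m_2}{n_2}-1\Big)\ \ge\ 0 .$$
Hence $v(f)\le-n_2\le-2$.

**Step 5: the case $n_2>m_2$.** The vertices $(n_1,m_1)$ and $(n_2,m_2)$ now lie strictly on opposite sides of the diagonal. They are joined by a chain of edges of $\Pi$ whose outer normals have positive coordinates.

Let $(\rho,\rho)$ be the point where this chain meets the diagonal. The coordinate $m$ strictly decreases along the chain, so
$$\rho>m_2\ge1. \tag{5}$$

Choose an edge of the chain containing $(\rho,\rho)$. Let $(n_-,m_-)$ and $(n_+,m_+)$ be its endpoints, with $n_-\le\rho\le n_+$. Let $(\alpha,\beta)$ be its primitive integral outer normal, and put $w=\alpha\operatorname{wt}+\beta\deg$. Then
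$$w(f)=\rho\,(\alpha+\beta)=\rho\,\iota. \tag{6}$$

Let $g$ be the $w$-top part of $f$, and put $h=g(x,y,z,1)\in\mathcal O(Z)$. The lowest and highest weights occurring in $h$ are $n_-$ and $n_+$. All weights occurring in $h$ are congruent modulo $\beta$, because $\alpha n+\beta m$ is constant on the edge and $\gcd(\alpha,\beta)=1$.

We check the numerical hypothesis of Proposition 3.1 for $\nu=n_+/\rho$. By (P4),
$$\rho(\alpha+\beta)=\alpha n_++\beta m_+\ge n_+\Big(\alpha+\frac\beta\kappa\Big).$$
Therefore
$$\nu\le\frac{\kappa(\alpha+\beta)}{\kappa\alpha+\beta}<\frac{\alpha+\beta}\alpha\le\beta+1. \tag{7}$$
If $\Gamma$ has no nonzero invariant form of degree $2\beta$, then (b) holds. Otherwise $\beta\ge N_0$, so $\beta^2\ge\kappa$ by (P4). In that case
$$\beta(\kappa\alpha+\beta)-\kappa(\alpha+\beta)=\kappa(\alpha-1)(\beta-1)+\beta^2-\kappa\ \ge\ 0 .$$
The first inequality of (7) then gives $\nu\le\beta$, so (a) holds.

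By Proposition 3.1, the form $\omega_Z/h^{1/\rho}$ is logarithmic. By (6) and Lemma 2.2, so is $\Omega_{F_0}/g^{1/\rho}$. By Lemma 2.1(2), so is $\Omega/f^{1/\rho}$. Evaluating at $v$ and using (5), we get $v(f)\le-\rho<-1$. ∎

## 6. Proofs of the main results

### Proof of Theorem B

Use the isomorphism to identify $\mathcal O(U)$ with $\mathcal O(U')$, and put $v=\operatorname{ord}_{S'}$. This valuation takes integer values and is negative on nonconstant regular functions. The volume forms of $U$ and $U'$ agree up to a scalar, so $A_\Omega(v)=-1$ by (1).

Let $f$ be a regular function with $v(f)=-1$. By Theorem 5.1, $f=Q(\ell)$ for a function $\ell$ of degree 1 on $U$ and a polynomial $Q$ in one variable. Then $-1=\deg Q\cdot v(\ell)$, so $\deg Q=1$ and $f$ has degree 1 on $U$. By symmetry, $U$ and $U'$ have the same functions of degree 1. In particular, $v$ takes the value $-1$ on each coordinate of $U$ of degree 1.

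We claim that $v=\operatorname{ord}_S$. Since $v(t)<0$, the centre of $v$ on $X$ lies in $S$. Let $k\geq 1$ be the value of $v$ on a local equation of $S$, and let $A_X(v)$ be its log discrepancy with respect to $X$. Since $\operatorname{div}\Omega=-2S$,
$$A_X(v)=2k-1. \tag{8}$$

Suppose that one of $x,y,z,t$ has degree 1 and, as a homogeneous coordinate on $X$, does not vanish identically on the centre. The reciprocal of the corresponding affine coordinate is then a local equation of $S$ at the generic point of the centre. So $k=1$. By (8), $v$ has log discrepancy 0 with respect to $(X,S)$. Since $X$ and $S$ are smooth along $S$, this forces $v=\operatorname{ord}_S$.

The only other possibility is that $d=1$ and the centre is the base point of $|-K_S|$. There the three divisors $S$, $\{z=0\}$ and $\{t=0\}$ of $X$ meet transversally. The values of $v$ on their local equations are $k$, $k-1$ and $k-1$. These are positive integers, so $k\ge2$. Hence
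$$A_X(v)\ge3k-2>2k-1,$$
which contradicts (8). This proves the claim.

Thus the two degree filtrations coincide. The threefold $X$ is the Proj of the Rees algebra of the degree filtration, so the isomorphism extends to $(X,S)\to(X',S')$. If $d=3$, the functions of degree at most 1 have basis $1,x,y,z,t$, so the isomorphism is affine-linear. ∎

### Proof of Theorem A

Let $S=\{F=0\}$ and $S'=\{F'=0\}$. Put $U=\{F=1\}$ and $U'=\{F'=1\}$. These are smooth affine del Pezzo threefolds. They are Milnor fibres of isolated quasi-homogeneous singularities in $\mathbb C^4$, and so are simply connected [Mi, §§6 and 9].

We have $\mathbb P\setminus S=U/\mu_e$, where $\mu_e$ acts through the grading. The action is free except over the singular points of $\mathbb P$. There are finitely many of these, and none if $d=3$. So the universal cover of the smooth locus of $\mathbb P\setminus S$ is the complement of a finite set in $U$.

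An isomorphism $\mathbb P\setminus S\to\mathbb P\setminus S'$ therefore lifts to an isomorphism of these finite étale covers. By normality it extends to an isomorphism $\Phi\colon U\to U'$. There is an $a\in(\mathbb Z/e)^*$ with $\Phi(\zeta\cdot p)=\zeta^a\cdot\Phi(p)$ for all $\zeta\in\mu_e$.

By Theorem B, $\Phi^*$ preserves degrees. The only characters of $\mu_e$ occurring in the functions of degree at most 1 are $\zeta\mapsto1$ and $\zeta\mapsto\zeta$. Considering $\Phi^*t$, we find $a=1$.

The pull-back of a coordinate of degree $j$ now has degree $j<e$ and transforms by $\zeta^j$. It is therefore a homogeneous polynomial of degree $j$. The same holds for $\Phi^{-1}$. Polynomials of degree less than $e$ inject into $\mathcal O(U)$ and $\mathcal O(U')$, so these two substitutions are mutually inverse graded automorphisms of $\mathbb C[x,y,z,t]$. They induce the required automorphism of $\mathbb P$. ∎

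### Proof of Corollary C

Comparing the groups of units and the Picard groups of the two complements shows that $H'$ is irreducible, of the same degree as $H$.

If $H$ is not birationally ruled, the isomorphism extends by [Pu, Proposition 1]. This applies when $\deg H\ge n+1$, since $H$ then has a nonzero canonical form. It also applies to smooth cubic and quartic threefolds. Indeed, these are rationally connected and irrational [CG, IM], whereas a rationally connected, birationally ruled threefold is rational.

The remaining case is that of a smooth cubic surface $H$. Then $H'$ is smooth by [BPV, Theorem C(2)], which says that a surface whose complement is isomorphic to that of a smooth cubic surface is smooth. Theorem A applies. ∎
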